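\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Class groups at $2$ and $3$]
{Quadratic fields whose class groups have no elements of order three or four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a positive proportion of imaginary quadratic fields have no
ideal class of order $3$ or $4$, as the Cohen--Lenstra--Gerth heuristics
predict. Each of the two conditions was known to hold with positive lower
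density, but the known densities add up to less than $1$.
We also show that for every $r$, a positive proportion of real quadratic
fields have narrow $4$-rank $r$ and class number prime to $3$,
and we give an application to the negative Pell equation.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Cohen and Lenstra \cite{CL} proposed a probabilistic model for the odd
part of the class group of a quadratic field, and Gerth \cite{Ge} extended
it to the $2$-part of the principal genus. In this model the parts
belonging to different primes are independent. Almost all that has been
proved about it concerns one prime at a time. We study the primes $2$ and
$3$ together.

By a \emph{discriminant} we mean the discriminant $D$ of a quadratic field.
Let $\Cl(D)$ be the narrow class group of $\Q(\sqrt D)$ and $h(D)$ its order.
We write
\[
h_n(D):=|\Cl(D)[n]|,\qquad h_3(D)=3^{r_3(D)},\qquad
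r_4(D):=\dim_{\F_2}\Cl(D)^2/\Cl(D)^4 .
\]
Thus $\Cl(D)$ has no element of order $3$ or $4$ exactly when
$r_3(D)=r_4(D)=0$, that is, when the principal genus $\Cl(D)^2$ has order
prime to $6$. A positive discriminant is \emph{special} if it has no
prime factor congruent to $3$ modulo $4$. There are $\asymp X/\sqrt{\log X}$
special discriminants up to $X$.

For the two ranks taken separately there are the following results.

\begin{thm}[Davenport--Heilbronn \cite{DH}]\label{thm:DH}
The mean of $h_3(D)-1$ over the discriminants of sign $\sigma$ is $c_\sigma$,
where $c_-=1$ and $c_+=1/3$. In particular $r_3(D)=0$ holds with lower
density at least $1/2$ for $D<0$, and at least $5/6$ for $D>0$.
\end{thm}

\begin{thm}[Fouvry--Kl\"uners \cite{FK1,FK2,FK3}]\label{thm:FK}
On each of the sets of negative, positive and special discriminants,
$r_4(D)$ has a limiting probability distribution.
With $\pi_r:=\prod_{i=1}^r(1-2^{-i})$, the density of $r_4(D)=r$ is
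$2^{-r^2}\pi_\infty/\pi_r^2$ for $D<0$ and
$2^{-r(r+1)}\pi_\infty/(\pi_r\pi_{r+1})$ for $D>0$.
\end{thm}

For $r=0,1,2$ these densities are about $0.289$, $0.578$, $0.128$ if $D<0$,
and $0.578$, $0.385$, $0.037$ if $D>0$. By adding densities one sees that
$r_3(D)=0$ and $r_4(D)=r$ hold together for a positive proportion of $D$
when $D<0$ and $r=1$, or when $D>0$ and $r\le1$. In all other cases the
two theorems allow the two conditions to exclude each other. This includes
the most basic case, $r_3(D)=r_4(D)=0$ with $D<0$, whose predicted density is
\[
\prod_{i\ge1}(1-2^{-i})(1-3^{-i})=0.161\ldots.
\]

Smith \cite{Sm} has since determined the distribution of the whole $2$-part
of $\Cl(D)^2$ for $D<0$. The results that involve both primes are of a
different kind. Belabas and Fouvry \cite{BF} showed that $3\nmid h(p)$ for
a positive proportion of the primes $p\equiv1\bmod4$.
Koymans, Pagano and Sofos \cite{KPS} found the order of magnitude of the
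mean of $h_{3\cdot2^k}(D)$. Koymans, Lemke Oliver, Sofos and Thorne
\cite{KLST} obtained an asymptotic formula for the mean of $h_6(D)$, a
quantity which does not involve the $4$-rank. The obstacle to going further,
as explained in \cite{KPS}, is that $r_4(D)$ depends on the Legendre symbols
among all the prime factors of $D$, including the large ones, and these
are hard to control when $D$ runs over discriminants of cubic fields.

To our knowledge it has remained open whether the basic case occurs
with positive lower density. We prove that it does.

\begin{thm}[Main Theorem]\label{thm:main}
A positive proportion of imaginary quadratic fields have no ideal class
of order $3$ or $4$. That is, for all large $X$,
\[
\#\{-X<D<0\mid r_3(D)=r_4(D)=0\}\gg X .
\]
\end{thm}

The proof also produces such discriminants with at most three prime
factors, and hence a statement about the class number itself.

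\begin{thm}\label{thm:eight}
There are $\gg X/\log X$ discriminants $-X<D<0$ for which $h(D)$ is
divisible by neither $3$ nor $8$.
\end{thm}

For real quadratic fields we settle the question for every $4$-rank.

\begin{thm}\label{thm:ranks}
Let $r\ge0$. For all large $X$,
\begin{align*}
\#\{0<D<X\mid r_4(D)=r,\ r_3(D)=0\}&\gg_r X,\\
\#\{-X<D<0\mid r_4(D)=r,\ r_3(D)\le1\}&\gg_r X.
\end{align*}
\end{thm}

The special discriminants have density zero, so Theorem \ref{thm:DH}
says nothing about them. Our method applies to them as well.

\begin{thm}\label{thm:pell}
For a positive proportion of the special discriminants $D$, the equation
$x^2-Dy^2=-1$ is soluble in integers and $h(D)$ is prime to $3$.
\end{thm}

The idea of the proof is to change the measure on the set of discriminants
before adding densities. We write $|D|=mn$, where $m$ is small and the block
of the R\'edei matrix belonging to $m$ is invertible, and we weight $n$ by a
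Selberg sieve. Bhargava, Taniguchi and Thorne \cite{BTT} showed, by means of
Shintani's zeta functions \cite{Sh} with congruence conditions, that cubic
discriminants have level of distribution $1/2$. It follows that the $D<0$
with $3\mid h(D)$ still carry at most half of the weight. The weight is
strong enough to give mass about $0.25$ to the primes $n$, mass $0.425$ to
the products of two primes, and mass at least $0.165$ to the products of
three. In these three cases $r_4(D)=0$ holds with probability $1$, $1/2$
and at least $1/4$, and the total exceeds $1/2$. In this way the symbols
among the large primes only have to be controlled as $D$ runs over integers,
and never as it runs over cubic discriminants.

Two ingredients have precedents. The block of the R\'edei matrix at the
small primes, with its diagonal twisted by the cofactor, is used for
upper bounds in \cite{KPS}. The evaluation of Selberg weights on products of
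two primes is as in Goldston, Graham, Pintz and Y\i ld\i r\i m \cite{GGPY}.
When $D>0$, $m=1$ and $n$ is prime, our argument reduces to an upper bound
sieve of the kind used in \cite{BF}.

\bigskip

Our theorems assert positivity only. We do not obtain the predicted
densities, nor the mean of $h_{12}(D)$. For $D<0$ and $r\ge2$ we are
not able to replace $r_3(D)\le1$ by $r_3(D)=0$ in Theorem \ref{thm:ranks}.

In Section \ref{sec:redei} we show that the block at the small primes takes
each corank with positive frequency (Proposition \ref{prop:thick}).
Section \ref{sec:main} contains the sieve argument
(Proposition \ref{prop:sieve}) and the deduction of Theorem \ref{thm:main}.
Theorems \ref{thm:eight}, \ref{thm:ranks} and \ref{thm:pell} are derived in
Section \ref{sec:other}.

\bigskip

\noindent
{\bf Notations.}
The letters $p,q,Q$ denote primes, and $e,\ell,m$ denote odd squarefree
positive integers. The number of prime factors of $n$ is $\omega(n)$, and
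$\pi(t)$ is the number of primes up to $t$. For odd $p$ we put
$p^*=(-1)^{(p-1)/2}p$, and for $p\nmid n$ we let $[n/p]\in\F_2$ be the
Legendre symbol written additively. Quadratic reciprocity then reads
$[q^*/p]=[p/q]$. Signs $\sigma=\pm$ are identified with $\pm1$,
and $t_+=\max(t,0)$. Finally,
\[
g(n):=\prod_{p\mid n}\frac1{p+1},\qquad
\rho(n):=\prod_{p\mid n}\Bigl(1+\frac1p\Bigr).
\]

\section{R\'edei matrices of prescribed corank}\label{sec:redei}

We first give a name to the data which determine a block of the
R\'edei matrix.

\begin{defn}
A \emph{marked integer} is a pair $s=(\ell,\delta)$, where $\ell$ is odd
and squarefree and $\delta=(\delta_p)_{p\mid\ell}\in\F_2^{\omega(\ell)}$.
Let $B(s)$ be the matrix over $\F_2$, indexed by the primes dividing $\ell$,
with entries
\[
B(s)_{pp}=\delta_p,\qquad B(s)_{pq}=[q^*/p]\quad(p\ne q),
\]
and let $a(s)=([-1/p])_{p\mid\ell}$. We define
\[
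r_-(s):=\dim\ker B(s),\qquad
r_+(s):=\dim\{x\in\ker B(s)\mid a(s)\cdot x=0\}.
\]
Both are $0$ if $\ell=1$. We call $(\ell',\delta')$ an \emph{extension} of
$s$ if $\ell\mid\ell'$ and $\delta'_p=\delta_p$ for all $p\mid\ell$.
For a set $\cS$ of marked integers we put
\[
\nu(s):=\frac1{2^{\omega(\ell)}\ell},\qquad
\nu(\cS;y):=\sum_{s=(\ell,\delta)\in\cS,\ \ell\le y}\nu(s).
\]
\end{defn}

Let $\cM_1$ be the set of all marked integers, and let $\cM_{1/2}$ consist of
those for which every prime factor of $\ell$ is $1$ modulo $4$.
Then $\nu(\cM_\alpha;y)\asymp(\log y)^\alpha$. This section is devoted to
the next statement.

\begin{prop}\label{prop:thick}
Let $\alpha\in\{1,1/2\}$, $\sigma=\pm$ and $r\ge0$. For all large $y$,
\[
\nu(\{s\in\cM_\alpha\mid r_\sigma(s)=r\};y)\gg_r(\log y)^\alpha .
\]
\end{prop}

Two lemmas are needed. For an odd discriminant $D$ and $\ell\mid D$, let
$D|_\ell$ be the marked integer $(\ell,\delta)$ with
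$\delta_p=[(D/p^*)/p]$. Fixing this $\delta_p$ amounts to saying which of the
two ramified quadratic extensions of $\Q_p$ is $\Q_p(\sqrt D)$.
The \emph{type modulo $\ell$} of a prime $Q\nmid2\ell$ is the pair
$(Q\bmod4,\ ([Q/p])_{p\mid\ell})$. There are $2^{\omega(\ell)+1}$ types.

\begin{lem}\label{lem:redei}
Let $s=(\ell,\delta)$ and $\sigma=\pm$. The primes $Q\nmid2\ell$ for which
$D=\sigma\ell Q$ is a discriminant with $D|_\ell=s$ are exactly those of one
type $\tau_\sigma(s)$, and different $\delta$ give different types.
For these $D$ we have $r_4(D)=r_\sigma(s)$.
\end{lem}

\begin{proof}
The conditions on $Q$ are $\sigma\ell Q\equiv1\bmod4$ and
$[Q/p]=\delta_p+[(\sigma\ell/p^*)/p]$ for $p\mid\ell$. This gives the first
assertion.

The matrix $A=B(D|_{\ell Q})$ is the R\'edei matrix of $D$, and R\'edei's
theorem (\cite{Re}; see also \cite[\S2.2]{KPS}) states that
$r_4(D)=\omega(D)-1-\operatorname{rank}A$. Each row of $A$ has sum zero.
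Hence $r_4(D)$ is the dimension of the kernel of the matrix obtained by
deleting the column $Q$. By reciprocity, the sum of the column $q$ is
\[
[(|D|/q)/q]+[(D/q^*)/q]=[(\sigma q/q^*)/q],
\]
which is $0$ if $\sigma=-$ and $[-1/q]$ if $\sigma=+$.
So if we replace the row $Q$ by the sum of all rows, we get $B(s)$ with one
extra row, equal to $0$ or to $a(s)$ respectively.
\end{proof}

Let $\pi(t;\ell,\tau)$ count the primes up to $t$ of type $\tau$ modulo $\ell$,
and put
\[
\Delta(\ell,y):=\max_{t\le y}\sum_\tau
\Bigl|\pi(t;\ell,\tau)-\frac{\pi(t)}{2^{\omega(\ell)+1}}\Bigr| .
\]

\begin{lem}\label{lem:types}
For $y,X\ge3$ we have
\[
\sum_{\ell\le y^4}\frac{\Delta(\ell,y)}\ell\ll\frac y{(\log y)^3},
\qquad
\sum_{\ell\le X^{3/4}}\Delta(\ell,X/\ell)\ll\frac X{(\log X)^2}.
\]
\end{lem}

\begin{proof}
We may assume that $y$ and $X$ are large. For $i\in\{0,1\}$ let
$P_{e,i}(t)=\sum_{2<Q\le t}(\frac{-1}Q)^i(\frac Qe)$. Throughout the proof
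the pair $(e,i)=(1,0)$ is excluded. Detecting types by characters gives
\[
\Delta(\ell,y)\le\sum_{e\mid\ell}\sum_i\max_{t\le y}|P_{e,i}(t)|
+O(4^{\omega(\ell)}).
\]
So the first bound will follow from
$\sum_{e\le y^4}e^{-1}\max_{t\le y}|P_{e,i}(t)|\ll y(\log y)^{-4}$.
With $H=\lceil(\log y)^5\rceil$ we have
\[
\max_{t\le y}|P_{e,i}(t)|\le\frac yH+1+\sum_{h=1}^H|P_{e,i}(hy/H)| .
\]
It therefore suffices to show that
\begin{equation}\label{eq:P}
\sum_{e\le y^4}\frac{|P_{e,i}(t)|}e\ll\frac y{(\log y)^9}
\qquad(y/H\le t\le y).
\end{equation}
The terms with $e\le(\log y)^{27}$ are covered by the Siegel--Walfisz theorem.
For the others we use the bilinear estimate
\[
\sum_{E\le e<2E}\ \sum_{N\le\ell<2N}b_eb'_\ell\Bigl(\frac\ell e\Bigr)
\ll EN(E^{-1/3}+N^{-1/3})\qquad(|b_e|,|b'_\ell|\le1),
\]
a consequence of Heath-Brown's large sieve \cite{HB};
see \cite[Lemma 15]{FK2}. Summing over dyadic $E$ and $N$, we find that these
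terms contribute $\ll y(\log y)^{-9}+y^{2/3}\log y$. This proves \eqref{eq:P}.

For the second bound, split the sum into ranges $L\le\ell<2L$ and apply the
first bound with $y=X/L\ge X^{1/4}$. Each range contributes $\ll X(\log X)^{-3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:thick}]
Call $\cS\subset\cM_\alpha$ \emph{thick} if $\nu(\cS;y)\gg(\log y)^\alpha$
for all large $y$. All sets below are subsets of $\cM_\alpha$.

\emph{Step 1. The set $\{r_-\le C\}$ is thick for some $C$.}
Take $\sigma=-$ if $\alpha=1$, and $\sigma=+$ if $\alpha=1/2$. In the latter
case $a(s)=0$, so $r_\sigma=r_-$ in both cases. Let $X=y^3$.
Take $s=(\ell,\delta)$ with $\ell\le y$ and $r_-(s)>C$, and a prime
$Q\in(y,X/\ell]$ of type $\tau_\sigma(s)$. By Lemma \ref{lem:redei},
$D=\sigma\ell Q$ is a discriminant with $r_4(D)>C$, and it is special if
$\alpha=1/2$. Different pairs $(s,Q)$ give different $D$.
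By Lemma \ref{lem:types} and the prime number theorem, their number is at least
\[
\nu(\{r_->C\};y)\frac X{3\log X}-O\Bigl(\frac X{(\log X)^2}\Bigr).
\]
Given $\varepsilon>0$, Theorem \ref{thm:FK} provides $C$ such that this number
is at most $\varepsilon X(\log X)^{\alpha-1}$ for large $X$. Then
$\nu(\{r_->C\};y)\le9\varepsilon(\log y)^\alpha+o(1)$, and it remains to take
$\varepsilon$ small.

\emph{Step 2. Let $\cS$ be thick, let $\cS'$ be another set and let $\beta>0$.
Suppose that each $s=(\ell,\delta)\in\cS\setminus\cS'$ has the following
property: for a proportion at least $\beta$ of the types modulo $\ell$, every
prime $p$ of that type admits an extension $(\ell p,\delta')\in\cS'$ of $s$.
Then $\cS'$ is thick.}

Consider these extensions for $\ell\le y<p\le y^2$. They are distinct, and
each has weight $\nu(s)/(2p)$. Partial summation and Lemma \ref{lem:types} give
\[
\sum_{\ell\le y}\frac1\ell\sum_\tau
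\Bigl|\sum_{\substack{y<p\le y^2\\ p\text{ of type }\tau}}\frac1p
-\frac1{2^{\omega(\ell)+1}}\sum_{y<p\le y^2}\frac1p\Bigr|\ll1 .
\]
Since $\sum_{y<p\le y^2}1/p\to\log2$, we obtain
$\nu(\cS';y^3)\ge\frac\beta3\nu(\cS\setminus\cS';y)-O(1)$.
Also $\nu(\cS';y^3)\ge\nu(\cS\cap\cS';y)$. Hence $\cS'$ is thick.

\emph{Step 3. Changing the corank.}
Let $s=(\ell,\delta)$ and $B=B(s)$. Let $V$ and $V'$ be the kernels of $B$ and
of its transpose. Both have dimension $c=r_-(s)$, and the image of $B$ is
$V'^\perp$. Let $p\equiv1\bmod4$, $p\nmid\ell$, and put $v=([p/q])_{q\mid\ell}$.
An extension $s'$ of $s$ to $\ell p$ has
\[
B(s')=\begin{pmatrix}B&v\\{}^tv&\delta_p\end{pmatrix},\qquad a(s')=(a(s),0).
\]

Suppose $c\ge1$, and choose nonzero $x\in V$ and $x'\in V'$. At least a
quarter of all $v$ satisfy $v\cdot x=v\cdot x'=1$. Such a $v$ is not in the
image of $B$, so $\ker B(s')=(V\cap v^\perp)\times\{0\}$ has dimension $c-1$.
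By Step 2, if $\{r_-\le c\}$ is thick then so is $\{r_-\le c-1\}$.
With Step 1 we conclude that $\{r_-=0\}$ is thick.

For any $c$, a proportion at least $4^{-c}$ of all $v$ lie in
$V^\perp\cap V'^\perp$. For such a $v$ write $v=Bx_0$ and choose
$\delta_p=v\cdot x_0$. Then
\begin{equation}\label{eq:up}
\ker B(s')=(V\times\{0\})\oplus\F_2\cdot(x_0,1).
\end{equation}
By Step 2 and induction, $\{r_-=r\}$ is thick for every $r$.

Finally suppose that $r_-(s)=r$ but $r_+(s)\ne r$. Then $a(s)$ does not vanish
on $V$. For the extension \eqref{eq:up} the kernel has dimension $r+1$ and
$a(s')$ does not vanish on it, so $r_+(s')=r$. One more application of
Step 2 shows that $\{r_+=r\}$ is thick.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

The following integrals measure the weight which the sieve gives to
products of $k$ primes.

\begin{defn}
For $k=2,3$ and $\eta\ge0$, let $\Omega_k(\eta)$ be the set of
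$u=(u_1,\dots,u_k)$ such that
\[
u_1+\dots+u_k=1,\qquad \eta<u_1<\dots<u_{k-1}<u_k-\eta .
\]
For $\theta>0$ we put
\begin{gather*}
w_\theta(u):=\sum_{I\subset\{1,\dots,k-1\}}(-1)^{|I|}
\Bigl(1-\frac1\theta\sum_{i\in I}u_i\Bigr)_+,\\
J_k(\theta,\eta):=\int_{\Omega_k(\eta)}w_\theta(u)^2\,
\frac{du_1\cdots du_{k-1}}{u_1\cdots u_k}.
\end{gather*}
For $k=1$ we let $\Omega_1(\eta)$ be the single point $u_1=1$, with
$w_\theta=J_1(\theta,\eta)=1$. We abbreviate $J_k(1/4,0)$ to $J_k$.
\end{defn}

\begin{lem}\label{lem:numerics}
We have $J_1+J_2/2+J_3/4>2$.
\end{lem}

\begin{proof}
For $k=2$ we have $w_{1/4}(u)=\min(4u_1,1)$, so
\[
J_2=\int_0^{1/4}\frac{16u\,du}{1-u}+\int_{1/4}^{1/2}\frac{du}{u(1-u)}
=16\log\frac43-4+\log3>1.70 .
\]
For $k=3$ we divide the domain into three parts, and use
\[
\int_b^{(1-u_1)/2}\frac{du_2}{u_2(1-u_1-u_2)}
=\frac1{1-u_1}\log\frac{1-u_1-b}b .
\]
If $u_1<1/4<u_2$, then $w_{1/4}=4u_1$. Put $t=4u_1$. By the concavity of the
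logarithm, this part contributes
\begin{align*}
\int_0^1\frac{t\log(3-t)}{1-t/4}\,dt
&\ge\int_0^1t\Bigl(1+\frac t4\Bigr)\bigl((1-t)\log3+t\log2\bigr)\,dt\\
&=\frac3{16}\log3+\frac{19}{48}\log2>0.480 .
\end{align*}
If $u_1>1/4$, then $w_{1/4}=1$. With $t=1/u_1-2$, this part contributes
\[
\int_1^2\frac{\log t}{1+t}\,dt\ge\frac{2\log2-1}3>0.128 .
\]
If $u_2<1/4$, put $t_i=4u_i$. Then $w_{1/4}=(t_1+t_2-1)_+$, and
$t_1t_2u_3\le3/4$ wherever this is nonzero. So this part contributes at least
\[
\frac43\iint_{0<t_1<t_2<1}(t_1+t_2-1)_+^2\,dt_1dt_2=\frac1{18}>0.055 .
\]
Therefore $J_3>0.66$, and $J_1+J_2/2+J_3/4>2.015$.
\end{proof}

All our theorems come from the next proposition.

\begin{prop}\label{prop:sieve}
Let $\sigma=\pm$, $r\ge0$ and $K\in\{1,3\}$, where $K=3$ is allowed only if
$\sigma=-$ and $r=0$. Let $j\ge1$ be an integer with
\begin{equation}\label{eq:condition}
(3^j-1)\sum_{k=1}^K2^{1-k}J_k>4c_\sigma .
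\end{equation}
Then there is $\kappa>0$ with the following property. Let $\cS$ be a fixed
nonempty set of marked integers $s$ with $r_\sigma(s)=r$. For all large $X$
there are
\[
\gg\nu(\cS;X^\kappa)\frac X{\log X}
\]
odd discriminants $D$ with $0<\sigma D<X$, $r_4(D)=r$ and $r_3(D)<j$ which
have the form $D=\sigma mQ_1\cdots Q_k$ with $1\le k\le K$ and $D|_m\in\cS$.
\end{prop}

The information on cubic fields that we need is the following.
Let $U$ be squarefree. For each $p\mid U$ let $\Sigma_p$ be a set of \'etale
cubic $\Q_p$-algebras, none of them totally ramified, and put
\[
\gamma_p:=\frac p{p+1}\sum_{F\in\Sigma_p}\frac1{\Disc_p(F)\,|\Aut(F)|},
\]
where $\Disc_p(F)$ is the power of $p$ generating the discriminant ideal.
For squarefree $d$ prime to $U$, let $N^\sigma(X;\Sigma,d)$ be the number of
isomorphism classes of nowhere totally ramified cubic fields $F$ with
$0<\sigma\Disc(F)<X$, $d\mid\Disc(F)$, and $F\otimes\Q_p\in\Sigma_p$ for all
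$p\mid U$.

\begin{thm}[{\cite[Theorems 1.3 and 1.4]{BTT}}]\label{thm:BTT}
For $1\le L\le X$ and $\varepsilon>0$,
\begin{multline*}
\sum_{\substack{d\le L\\(d,U)=1}}\mu(d)^2
\Bigl|N^\sigma(X;\Sigma,d)
-\frac{3c_\sigma X}{2\pi^2}\,g(d)\prod_{p\mid U}\gamma_p\Bigr|\\
\ll_\varepsilon X^\varepsilon\bigl(X^{2/3}L^{2/3}U^{8/3}+X^{5/6}\bigr).
\end{multline*}
\end{thm}

Here we have moved the secondary terms of \cite{BTT} into the error. Their
local factors are at most $1$, and are $O(1/p)$ for $p\mid d$ by
\cite[Table 1]{BTT}, so their sum is $O(X^{5/6+\varepsilon})$.
See also \cite[\S2]{KLST}, where a slip in the proof in \cite{BTT} is corrected.

We now introduce the weights. Fix real numbers $\theta,\eta,\kappa$ with
\begin{equation}\label{eq:parameters}
\frac15<\theta<\frac14,\qquad 0<\kappa<\eta<\frac14,\qquad 15\kappa<1-4\theta,
\end{equation}
and put $R=X^\theta$. Below, $o(1)$ refers to $X\to\infty$ and is uniform in
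$m\le X^\kappa$. For squarefree $n$ let
$G_n(t)=\sum_{d\le t,\,(d,n)=1}\mu(d)^2/d$. For $m\le X^\kappa$ define
\[
\lambda_d:=\mu(d)\rho(d)\frac{G_{2md}(R/d)}{G_{2m}(R)}
\]
if $d\le R$ is squarefree and prime to $2m$, and $\lambda_d:=0$ otherwise. Put
\[
W_m(D):=\Bigl(\sum_{d\mid D}\lambda_d\Bigr)^2 .
\]
Since $g(p)/(1-g(p))=1/p$, the $\lambda_d$ are Selberg's weights for the density
$g$ and the primes not dividing $2m$. Hence \cite[Chapter 3]{HR}
\begin{equation}\label{eq:selberg}
|\lambda_d|\le1,\qquad
\sum_{d_1,d_2}\lambda_{d_1}\lambda_{d_2}\,g(\operatorname{lcm}(d_1,d_2))
=\frac1{G_{2m}(R)}.
\end{equation}
From $G_1(t)=\sum_{b\mid n}G_n(t/b)/b$ we get
\begin{equation}\label{eq:G}
G_1(t)\le\rho(n)G_n(t)\le G_1(nt),
\end{equation}
and $G_1(t)=6\pi^{-2}\log t+O(1)$ for $t\ge1$. Moreover, if $(d,2m)=1$, then
$0\le G_{2m}(t)-G_{2md}(t)\le G_{2m}(t)\sum_{p\mid d}1/p$.
Consequently, if $d$ is a product of at most two distinct primes exceeding
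$X^\eta$, then
\begin{equation}\label{eq:lambda}
\lambda_d=\mu(d)\Bigl(1-\frac{\log d}{\log R}\Bigr)_++O(\kappa)+o(1),
\end{equation}
with an absolute implied constant.

\begin{lem}\label{lem:upper}
For every marked integer $s=(m,\delta)$ with $m\le X^\kappa$,
\[
\sum_D(h_3(D)-1)W_m(D)\le\Bigl(\frac{c_\sigma}\theta+o(1)\Bigr)
\frac{\nu(s)X}{2\log X},
\]
where $D$ runs over the odd discriminants with $0<\sigma D<X$, $m\mid D$ and
$D|_m=s$.
\end{lem}

\begin{proof}
By class field theory, $h_3(D)-1$ is twice the number of cubic fields $F$ of
discriminant $D$, and as $D$ varies these are exactly the nowhere totally
ramified cubic fields. If $p\mid D$, then
$F\otimes\Q_p\cong\Q_p\times\Q_p(\sqrt D)$. So the conditions on $D$ are local
specifications with $U=2m$. At $2$ we allow all unramified algebras, and
$\gamma_2=2/3$. At $p\mid m$ we allow one partially ramified algebra, and
$\gamma_p=g(p)/2$.

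Expand $W_m$ and apply Theorem \ref{thm:BTT} with $L=R^2$. Each $d$ is the
least common multiple of $3^{\omega(d)}\ll X^\varepsilon$ pairs. By
\eqref{eq:selberg}, our sum is
\[
\frac{2c_\sigma X}{\pi^2}\cdot\frac{g(m)}{2^{\omega(m)}G_{2m}(R)}
+O\bigl(X^\varepsilon(X^{(2+4\theta)/3}m^{8/3}+X^{5/6})\bigr).
\]
By \eqref{eq:G} we have
$1/G_{2m}(R)\le(\pi^2/4+o(1))\rho(m)/\log R$. Since $g(m)\rho(m)=1/m$, the main
term satisfies the required bound. Since $\nu(s)\ge m^{-2}$, the error term is
\[
\ll\nu(s)X^{1+\varepsilon}
\bigl(X^{(14\kappa-(1-4\theta))/3}+X^{2\kappa-1/6}\bigr),
\]
which is negligible for small $\varepsilon$ by \eqref{eq:parameters}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sieve}]
We may assume $X\notin\Z$. By monotone convergence,
$J_k(1/4,\eta)\to J_k$ as $\eta\to0$. For fixed $\eta>0$, $J_k(\theta,\eta)$ is
continuous in $\theta$. So by \eqref{eq:condition} we can fix first $\eta$ and
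then $\theta$, in the ranges \eqref{eq:parameters}, such that
\begin{equation}\label{eq:gap}
(3^j-1)J>\frac{c_\sigma}\theta,\qquad\text{where}\quad
J:=\sum_{k=1}^K2^{1-k}J_k(\theta,\eta).
\end{equation}
The number $\kappa$ will be chosen at the end. Put
\[
Z:=\nu(\cS;X^\kappa)\frac X{2\log X}.
\]
As $\cS$ is nonempty, $Z\gg X/\log X$.

We construct a set $\cB$ of discriminants. Take $s=(m,\delta)\in\cS$ with
$m\le X^\kappa$, and $1\le k\le K$. Take primes $Q_i=X^{u_i}$ for $i<k$ such
that $u\in\Omega_k(\eta)$, where $u_k:=1-u_1-\dots-u_{k-1}$.
Put $\ell=mQ_1\cdots Q_{k-1}$. Since $u_k\ge1/3$, we have $\ell\le X^{3/4}$.

For each such choice we fix one extension $s'$ of $s$ to $\ell$ with
$r_\sigma(s')=r$. If $k=1$ we take $s'=s$. If $k>1$, then $\sigma=-$ and $B(s)$
is invertible. When a row and a column are added to an invertible matrix over
$\F_2$, one of the two values of the new diagonal entry keeps it invertible.
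So $s'$ exists in this case too.

Finally take a prime $Q_k$ of type $\tau_\sigma(s')$ modulo $\ell$ with
\begin{equation}\label{eq:last}
\frac X{\ell\log X}<Q_k\le\frac X\ell ,
\end{equation}
and put $D=\sigma\ell Q_k$ into $\cB$. By Lemma \ref{lem:redei}, $D$ is a
discriminant with $D|_m=s$ and $r_4(D)=r$.

We have $Q_k>X^{u_k-\kappa}/\log X$. So for large $X$ the prime $Q_k$ exceeds
$X^{1/4}$, and it exceeds $Q_{k-1}$ if $k>1$. Thus $m$ is the product of the prime
factors of $D$ up to $X^\eta$, and $Q_1<\dots<Q_k$ are the others. In particular
$D$ determines all the choices made, and we may write $W(D)=W_m(D)$.
Since $Q_k>R$, only the divisors of $Q_1\cdots Q_{k-1}$ contribute to $W(D)$.
By \eqref{eq:selberg} and \eqref{eq:lambda},
\[
W(D)\le16,\qquad W(D)=w_\theta(u)^2+O(\kappa)+o(1).
\]

We now sum $W(D)$ over $\cB$. The weight does not depend on $Q_k$. We replace the
number of admissible $Q_k$ by $2^{-\omega(\ell)-1}$ times the number of all primes
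in \eqref{eq:last}. A given $\ell$ determines $m,Q_1,\dots,Q_{k-1}$, and different
$\delta$ lead to different types. So by Lemma \ref{lem:types} the total error is
\[
\ll\sum_{\ell\le X^{3/4}}\Delta(\ell,X/\ell)\ll\frac X{(\log X)^2}=o(Z).
\]
We have $\omega(\ell)+1=\omega(m)+k$ and $\log(X/\ell)\le u_k\log X$. By the prime
number theorem, the substituted quantity is at least
\[
(1+o(1))\,\frac{\nu(s)X}{2\log X}\cdot\frac{2^{1-k}}{Q_1\cdots Q_{k-1}u_k}.
\]
By Mertens' theorem,
\[
\sum_{Q_1,\dots,Q_{k-1}}\frac{w_\theta(u)^2}{Q_1\cdots Q_{k-1}u_k}
=J_k(\theta,\eta)+o(1),
\]
and the same sum without the factor $w_\theta(u)^2$ is $O_\eta(1)$. Therefore
\begin{equation}\label{eq:lower}
\sum_{D\in\cB}W(D)\ge\bigl(J-O_\eta(\kappa)-o(1)\bigr)Z .
\end{equation}

On the other hand, all terms in Lemma \ref{lem:upper} are nonnegative, and
$h_3(D)-1\ge3^j-1$ if $r_3(D)\ge j$. Summing that lemma over $s$ gives
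\begin{equation}\label{eq:upper}
\sum_{\substack{D\in\cB\\ r_3(D)\ge j}}W(D)
\le\Bigl(\frac{c_\sigma}{(3^j-1)\theta}+o(1)\Bigr)Z .
\end{equation}
By \eqref{eq:gap}, we can fix $\kappa$ so small that the right side of
\eqref{eq:lower} exceeds that of \eqref{eq:upper} by $\gg Z$.
Since $W(D)\le16$, there are $\gg Z$ discriminants $D\in\cB$ with $r_3(D)<j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\sigma=-$, $r=0$, $K=3$ and $j=1$. Since $c_-=1$, the condition
\eqref{eq:condition} is Lemma \ref{lem:numerics}. Let $\cS$ be the set of all marked
integers with $r_-(s)=0$. Then $\nu(\cS;X^\kappa)\gg\log X$ by
Proposition \ref{prop:thick}, and Proposition \ref{prop:sieve} gives $\gg X$
discriminants $-X<D<0$ with $r_3(D)=r_4(D)=0$.
\end{proof}

\section{Other families of discriminants}\label{sec:other}

The remaining theorems correspond to other choices in
Proposition \ref{prop:sieve}.

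\begin{proof}[Proof of Theorem \ref{thm:eight}]
Take again $\sigma=-$, $r=0$, $K=3$ and $j=1$, but let $\cS$ consist of the single
marked integer with $\ell=1$. We obtain $\gg X/\log X$ discriminants with
$r_3(D)=r_4(D)=0$ and $\omega(D)\le3$. By genus theory the $2$-part of $\Cl(D)$ is
then $(\Z/2\Z)^{\omega(D)-1}$, which has order at most $4$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:ranks} and \ref{thm:pell}]
For $K=1$ the condition \eqref{eq:condition} reads $3^j-1>4c_\sigma$. It holds for
$(\sigma,j)=(+,1)$ and for $(\sigma,j)=(-,2)$. With
$\cS=\{s\in\cM_1\mid r_\sigma(s)=r\}$, Propositions \ref{prop:thick} and
\ref{prop:sieve} give Theorem \ref{thm:ranks}.

Now take $(\sigma,j)=(+,1)$, $K=1$ and $\cS=\{s\in\cM_{1/2}\mid r_+(s)=0\}$.
The same propositions give $\gg X/\sqrt{\log X}$ odd discriminants $D=mQ_1<X$ with
$r_3(D)=r_4(D)=0$. Since $D\equiv m\equiv1\bmod4$, also $Q_1\equiv1\bmod4$, and so
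$D$ is special. By the criterion of R\'edei and Reichardt (see \cite{FK3}), the
fundamental unit of $\Q(\sqrt D)$ has norm $-1$ whenever $D$ is special and
$r_4(D)=0$. Its cube lies in $\Z[\sqrt D]$ and gives a solution of
$x^2-Dy^2=-1$. This proves Theorem \ref{thm:pell}.
\end{proof}

\end{document}
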